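# Brin's holonomy conjecture for real-analytic four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brin conjectured that the frame flow of a closed negatively curved $n$-manifold is ergodic whenever the holonomy group is $\mathrm{SO}(n)$. We prove this for all real-analytic metrics in dimension four, with no pinching assumption. For smooth metrics we prove it under pointwise pinching greater than $1/8$ when $n=4$, and greater than $2/11$ when $n\equiv2 \pmod 4$. The best previous pinching constant was $1/4$. We also show that transparent unitary connections on closed negatively curved manifolds of dimension at least three are trivial.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\ge3$ with negative sectional curvature. Let $P$ be its bundle of oriented orthonormal frames. The *frame flow* moves a frame $(e_1,\dots,e_n)$ by parallel transport along the geodesic tangent to $e_1$. It preserves the natural volume on $P$.

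Brin [4, Conjectures 2.6 and 2.9] made two conjectures about its ergodicity.

* **Pinching conjecture.** The flow is ergodic if $M$ is strictly $1/4$-pinched.
* **Holonomy conjecture.** The flow is ergodic if the holonomy group is $\mathrm{SO}(n)$.

### Previous results

Ergodicity holds for an open and dense set of metrics [4]. Brin and Gromov [5] proved it for every metric when $n$ is odd and $n\neq7$.

In the other dimensions, Brin–Karcher [6] and Burns–Pollicott [7] proved it for pinching close to $1$. Cekić, Lefeuvre, Moroianu and Semmelmann [10] lowered the constants, reaching $0.2928\ldots$ for $n=4$ and about $0.28$ for $n\equiv 2\pmod 4$, $n\ne134$. In 2026, H. Zhang and S. Zhang [17] proved the pinching conjecture in all dimensions.

Pinching alone cannot go further, because complex hyperbolic manifolds are $1/4$-pinched and their frame flows are not ergodic. To my knowledge, the holonomy conjecture has remained open in every even dimension $n\ge4$, even for analytic metrics.

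### New results

**Theorem A.** *Let $n=4$ and let the metric be real-analytic. Then the frame flow is ergodic if and only if the holonomy group is $\mathrm{SO}(4)$. If it is not ergodic, then $M$ or a double cover of $M$ is Kähler.*

Write $\kappa=-\sec>0$. Let $\kappa_-(x)$ and $\kappa_+(x)$ be the minimum and maximum of $\kappa$ over the planes in $T_xM$.

**Theorem B.** *Let the metric be smooth, and assume one of the following:*

1. *$n=4$ and $\kappa_->\frac18\kappa_+$ at every point;*
2. *$n\equiv2\pmod4$ and $\kappa_->\frac2{11}\kappa_+$ at every point.*

*Then the frame flow is ergodic if and only if the holonomy group is $\mathrm{SO}(n)$. If it is not ergodic, then $M$ or a double cover of $M$ is Kähler.*

These theorems do not give the whole holonomy conjecture. In particular, the case of smooth four-manifolds without pinching remains open.

Section 7 proves a complementary result on transparent connections (Theorem C) by a short independent argument.

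### Method

Non-ergodicity produces a field of polynomials $\langle f(v),w\rangle$ in two vector variables. Such polynomials are studied by De Bie, Eelbode and Roels [11]. They first remove all multiples of $|v|^2$ and $|w|^2$ with the extremal projector, and only then decompose, using the generators of the transvector algebra. In bidegree $(k,1)$ and in their notation, this gives
$$\mathcal H_k\otimes\mathcal H_1=S_u\mathcal H_{k+1}\oplus\mathcal H_{k,1}\oplus C\,\mathcal H_{k-1}.$$
The condition $f(v)\perp v$ removes the first summand. In dimension four, which [11] excludes, the second summand splits in two.

We likewise work modulo $|v|^2$. The kernel of the extremal projector is an ideal, so the reduced polynomials form a *ring*. In the variable $v$ it is the ring of functions on the complex null cone. We can therefore multiply and factor solutions, take logarithms, and integrate over the Stiefel manifold of null vectors $e_1+ie_2$.

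This leads to a logarithmic version of the Pestov identity (Proposition 5), in which only sectional curvatures appear. A factorisation argument then removes the need for pinching. We derive directly the few formulas that we need.

## 2. Reduction to the null cone

In Sections 2–6, either $n=4$ or $n\equiv2\pmod4$. We extend the metric $\langle\cdot,\cdot\rangle$ complex-bilinearly and put $q(v)=\langle v,v\rangle$.

One direction of Theorems A and B is classical. The manifold $M$ is locally irreducible and not Ricci-flat, and it has rank one if it is locally symmetric. By Berger's classification [3, Ch. 10], its restricted holonomy group in our dimensions is $\mathrm{SO}(n)$ or $\mathrm U(n/2)$.

In the second case there is a parallel complex structure $J$, defined on $M$ up to sign. Then $M$ or a double cover is Kähler, and $\langle Je_1,e_2\rangle^2$ is a nonconstant flow-invariant function on $P$. It therefore suffices to prove:

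> If the frame flow is not ergodic, then some finite cover of $M$ is Kähler.

We use three known results.

**(F1)** If the frame flow is not ergodic, then on a finite cover there is a smooth unit vector $f(x,v)\perp v$, defined for unit tangent vectors $v$, which is parallel along every geodesic [10, §3]. For $n=134$, [10] leaves one further possibility, a reduction of $TS^{133}$ to the adjoint group of type $E_7$. Martínez-Sandoval [13] has excluded it.

**(F2)** Such an $f$ has a finite expansion in spherical harmonics in $v$ [12, Theorem 4.1].

**(F3)** A complete simply connected nearly Kähler manifold is the product of a Kähler manifold and a strict nearly Kähler manifold, and the latter has positive Ricci curvature [14]. Hence a closed negatively curved nearly Kähler manifold is Kähler.

**Lemma 1.** *Suppose that the frame flow is not ergodic and that no finite cover is Kähler. After passing to a finite cover, there are an odd integer $k\ge3$ and a smooth field of real homogeneous polynomial maps $f:T_xM\to T_xM$ of degree $k$ such that*
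$$(\nabla_vf)(v)=0,\qquad \langle f(v),v\rangle=0,\qquad\langle f(v),f(v)\rangle=q(v)^k \tag{1}$$
*for all complex $v$, and $f$ does not vanish on all null vectors. If the metric is analytic, so is $f$.*

*Proof.* Take $f$ from (F1). Its even part in $v$ is also parallel along geodesics, so it has constant length by ergodicity of the geodesic flow. If that length were nonzero, we would obtain an even unit tangent field on $S^{n-1}$. As a self-map of the sphere, a unit tangent field has degree one, whereas an even map has even degree. So $f$ is odd.

Let $k$ be the highest harmonic degree in $f$, which is finite by (F2). Multiply the lower components by powers of $q$ to make $f$ homogeneous of degree $k$. Then (1) holds. The top harmonic component is nonzero, so $f$ is not divisible by $q$ and does not vanish on the null cone.

If $k=1$, then $f(v)=Jv$ with $J$ skew and orthogonal, and $(\nabla_vJ)v=0$. Thus $J$ is nearly Kähler, hence Kähler by (F3). So $k\ge3$.

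The operator $f\mapsto(\nabla_vf)(v)$ has injective symbol, namely multiplication by a nonzero linear form. The last assertion follows from analytic elliptic regularity. ∎

We will show that no such $f$ exists under the hypotheses of Theorem A or B.

## 3. A maximum principle and Theorem B(2)

Let $H_i$ be the standard horizontal vector fields on $P$. They preserve volume, and $H_i$ acts on the frame components of a tensor as $\nabla_{e_i}$. Let $Y_{ij}$ be the vertical field given by $\dot e_i=e_j$, $\dot e_j=-e_i$.

With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, put
$$K=-R(e_1,e_2),\qquad K_{ij}=\langle Ke_i,e_j\rangle,\qquad \xi=e_1+ie_2 .$$
Then $\kappa=\kappa(e_1\wedge e_2)=K_{21}$, and
$$[H_1,H_2]=\sum_{i<j}K_{ij}Y_{ij},\qquad K\xi=i\kappa\,\xi+\sum_{c\ge3}(K_{1c}+iK_{2c})e_c . \tag{2}$$
The first formula is the Ricci identity. We write $(\cdot,\cdot)$ for the Hermitian product, linear in the first argument.

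**Lemma 2.** *Let $\Phi$ be a smooth field of tensor-valued homogeneous polynomials of degree $l$ with $(\nabla_v\Phi)(v)=0$. At a maximum point of $|\Phi(\xi)|$ on $P$,*
$$l\kappa\,|\Phi(\xi)|^2\le\operatorname{Im}\big(K\cdot\Phi(\xi),\Phi(\xi)\big).$$

*Proof.* Let $u$ be the vector of frame components of $\Phi(\xi)$. Then $(H_1+iH_2)u=0$, so $(H_1^2+H_2^2)u=-i[H_1,H_2]u$. At a maximum point,
$$0\ge\tfrac12(H_1^2+H_2^2)|u|^2\ge\operatorname{Im}([H_1,H_2]u,u).$$
By (2), $[H_1,H_2]u=d\Phi_\xi(K\xi)-K\cdot u$.

For $c\ge3$, the equations $Y_{1c}|u|^2=Y_{2c}|u|^2=0$ say that the real and imaginary parts of $(d\Phi_\xi(e_c),u)$ vanish. Euler's identity then gives $(d\Phi_\xi(K\xi),u)=il\kappa|u|^2$, and the claim follows. ∎

*Proof of Theorem B(2).* Let $f$ be as in Lemma 1. Since $\langle f(\xi),\xi\rangle=0$, we can write $f(\xi)=h\xi+w$ with $w\in\operatorname{span}_{\mathbb C}(e_3,\dots,e_n)$.

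Suppose that $w\not\equiv0$. Apply Lemma 2 to $\Phi(v)=v\wedge f(v)$, for which $l=k+1$ and $\Phi(\xi)=\xi\wedge w$. At the maximum point we obtain
$$(k+1)\kappa\le\kappa+\frac{\operatorname{Im}(Kw,w)}{|w|^2}.$$
Berger's inequality [2] bounds $|\langle R(e_1,e_2)y,z\rangle|$ by $\frac23(\kappa_+-\kappa_-)$ when $e_1,e_2,y,z$ are orthonormal. The same bound therefore holds for the norm of the compression of $K$ to $\{e_1,e_2\}^\perp$. Hence
$$3\kappa_-\le k\kappa\le\tfrac23(\kappa_+-\kappa_-).$$
This gives $\kappa_-\le\frac2{11}\kappa_+$, contrary to the hypothesis.

Thus $f(\xi)=h\xi$ with $h\not\equiv0$. Lemma 2 applied to $\Phi=f$ now gives $k\kappa\le\kappa$, which contradicts $k\ge3$. ∎

## 4. Curvature averages over algebraic curves

In Sections 4–6 we take $n=4$. We recall the usual spinor description [1]. Locally
$$T_{\mathbb C}M=S^+\otimes S^-,\qquad \Lambda^\pm_{\mathbb C}=\operatorname{Sym}^2S^\pm=\mathfrak{sl}(S^\pm).$$
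Each $S^\pm$ has rank two and carries a parallel symplectic form $\varepsilon$ and a parallel antilinear map $j$ with $j^2=-1$. The metric is $\varepsilon\otimes\varepsilon$, and complex conjugation is $j\otimes j$. The null vectors are the products $\xi=\pi\otimes\rho$.

Fix a point of $M$, and let $Z$ be the Grassmannian of oriented tangent planes there. The map $e_1\wedge e_2\mapsto[e_1+ie_2]$ identifies $Z$ with $\mathbb P(S^+)\times\mathbb P(S^-)$. Writing
$$e_1\wedge e_2=(n_1+n_2)/\sqrt2,\qquad n_1\in\Lambda^+,\quad n_2\in\Lambda^-,$$
identifies the two factors conformally with unit spheres. The standard metric on $Z$ is a constant multiple of the product metric on $S^2\times S^2$.

A nonzero polynomial of bidegree $(a,b)\ne(0,0)$ in $(\pi,\rho)$ defines a complex curve $D\subset Z$. Integrals over $D$ count multiplicities. We write $\operatorname{av}_D$ for the average with respect to area on $D$, and $\operatorname{av}_Z$ for the average over $Z$. Put
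$$\beta=\frac{|a-b|}{a+b}.$$

**Lemma 3.** *Let $\chi$ be a quadratic form on $\Lambda^2$ that is nonnegative on $Z$. Then*
$$\operatorname{av}_D\chi\le(2+\beta)\operatorname{av}_Z\chi .$$

*Proof.* By continuity we may assume that $\chi>0$ on $Z$. By Finsler's lemma, known here as Thorpe's trick [16], the form $\chi+t(|n_1|^2-|n_2|^2)$ is positive definite for some real $t$. So $\chi|_Z$ is a sum of squares of linear forms.

It thus suffices to treat $\chi=(c_1z_1+c_2z_2)^2$, where $z_i$ is a height function on the $i$-th unit sphere. In this case $\operatorname{av}_Z\chi=(c_1^2+c_2^2)/3$.

Let $\omega_i=dz_i\wedge d\vartheta_i$ be the area forms in cylindrical coordinates, oriented by the complex structures. The area form of $D$ is proportional to $\omega_1+\omega_2$. The masses $m_i=\int_D\omega_i$ are $4\pi a$ and $4\pi b$ in some order. The degree formula gives $\int_Dz_i^2\omega_i=m_i/3$.

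The smooth one-forms $\gamma_i=(1-z_i^2)\,d\vartheta_i$ satisfy $d\gamma_i=-2z_i\omega_i$. Stokes' theorem on the normalisation of $D$ gives
$$\int_D2z_1z_2(\omega_1+\omega_2)=\int_D(dz_2\wedge\gamma_1+dz_1\wedge\gamma_2).$$
Therefore
$$\int_D\chi\,(\omega_1+\omega_2)=c_1^2\Big(\frac{m_1}3+m_2\Big)+c_2^2\Big(\frac{m_2}3+m_1\Big)-Q,$$
where
$$Q=\int_D\Big[c_1^2(1-z_1^2)\,\omega_2+c_2^2(1-z_2^2)\,\omega_1-c_1c_2\,(dz_2\wedge\gamma_1+dz_1\wedge\gamma_2)\Big].$$

We claim that $Q\ge0$. Take a local holomorphic coordinate on the normalisation, with Euclidean area element $dA$. Both projections are weakly conformal, with dilations $r_1,r_2\ge0$. Thus
$$\omega_i=r_i^2\,dA,\qquad |dz_i|=|\gamma_i|=r_i\sqrt{1-z_i^2}.$$
The integrand of $Q$ is therefore at least
$$\Big(|c_1|\,r_2\sqrt{1-z_1^2}-|c_2|\,r_1\sqrt{1-z_2^2}\Big)^2dA\ \ge0 .$$

Finally, both $m_1/3+m_2$ and $m_2/3+m_1$ are at most $\frac13(2+\beta)(m_1+m_2)$. ∎

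**Corollary 4.** *At every point of $M$,*
$$2\operatorname{av}_Z\kappa-\operatorname{av}_D\kappa\ \ge\ \kappa_--\frac{\beta}{2+\beta}(\kappa_+-\kappa_-).$$

*Proof.* Apply Lemma 3 to $\chi=\kappa-\kappa_-$. It gives
$$\operatorname{av}_D\chi-2\operatorname{av}_Z\chi\le\frac{\beta}{2+\beta}\operatorname{av}_D\chi\le\frac{\beta}{2+\beta}(\kappa_+-\kappa_-).\qquad∎$$

## 5. A logarithmic vanishing theorem

For $a+b$ even, let $V_{a,b}$ be the bundle of polynomials of bidegree $(a,b)$ in $(\pi,\rho)$. It is associated with $P$, so no spin structure is needed. Define
$$(\mathcal XF)(\pi,\rho)=(\nabla_\xi F)(\pi,\rho),\qquad\xi=\pi\otimes\rho .$$
The operator $\mathcal X$ is a derivation that raises bidegree by $(1,1)$. We use the same definition for spinor-valued and tensor-valued polynomials. The tautological polynomials $\pi$ and $\rho$ are annihilated by $\mathcal X$.

**Proposition 5.** *Let the metric be smooth and let $a+b>0$ be even. Assume that*
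$$\kappa_->\frac{\beta}{2+2\beta}\,\kappa_+ \tag{3}$$
*everywhere. Suppose that a smooth section $F$ of $V_{a,b}$ satisfies*
$$\mathcal XF=\lambda(\xi)F \tag{4}$$
*for some smooth complex one-form $\lambda$ on $M$. Then $F=0$.*

Condition (3) is automatic when $a=b$. For $a=b$ and $\lambda=0$, the proposition is the known vanishing of trace-free conformal Killing tensors in negative curvature. What matters below is that $\lambda$ is arbitrary.

*Proof.* Fix model spinors $\pi_0,\rho_0$ whose product is $(1,i,0,0)$. Define $u:P\to\mathbb C$ by expressing $F$ in a frame and evaluating at $(\pi_0,\rho_0)$. By (4), there is a constant $C_0$ with
$$|(H_1+iH_2)u|\le C_0|u|. \tag{5}$$

Put $m=(a+b)/2$. Then
$$Y_{12}u=-imu,\qquad Y_{34}u=im'u,\qquad Y_{2c}u=iY_{1c}u\quad(c=3,4), \tag{6}$$
where $m'=\pm(a-b)/2$. The first two equations record the weights of $\pi_0$ and $\rho_0$. The third holds because the null rotations $\xi\wedge e_c$ annihilate both spinors.

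**Step 1: an inequality on $P$.** For $t>0$ consider the smooth one-form
$$\theta_t=\frac{\operatorname{Im}(\bar u\,du)}{|u|^2+t}.$$
We have $d\theta_t=2t(|u|^2+t)^{-2}\,d\operatorname{Re}u\wedge d\operatorname{Im}u$, and hence
$$d\theta_t(H_1,H_2)=\frac{t}{2(|u|^2+t)^2}\Big(|(H_1-iH_2)u|^2-|(H_1+iH_2)u|^2\Big).$$
Since $H_1$ and $H_2$ preserve volume, (5) gives
$$\int_P\theta_t([H_1,H_2])=-\int_Pd\theta_t(H_1,H_2)\le\frac{C_0^2}2\int_P\frac{t|u|^2}{(|u|^2+t)^2}.$$
The last integrand is at most $1/4$ and tends pointwise to zero. So
$$\limsup_{t\to0}\int_P\theta_t([H_1,H_2])\le0. \tag{7}$$

**Step 2: passage to the limit.** Let $\Omega=\{x:F_x\neq0\}$. The integrand in (7) vanishes over $M\setminus\Omega$.

For $x\in\Omega$, the function $\varphi=\log|u|$ descends to $Z=Z_x$ and is smooth off the curve $D_x=\{F_x=0\}$. Give $Z$ its standard metric, for which the $Y_{1c},Y_{2c}$ project to an orthonormal frame. Gradients and Laplacians below are taken on $Z$.

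The symmetries of the curvature tensor and (6) give
$$Y_{1c}\kappa=2K_{2c},\qquad Y_{2c}\kappa=-2K_{1c},$$
$$\operatorname{Im}\frac{Y_{1c}u}u=-Y_{2c}\varphi,\qquad\operatorname{Im}\frac{Y_{2c}u}u=Y_{1c}\varphi .$$
Substituting into (2), we find that wherever $u\ne0$,
$$\theta_t([H_1,H_2])=\frac{|u|^2}{|u|^2+t}\Big(m\kappa+m'K_{34}+\tfrac12\langle\operatorname{grad}\kappa,\operatorname{grad}\varphi\rangle\Big). \tag{8}$$

On almost every sphere of either ruling of $Z$, the function $\varphi$ is a constant plus a sum of $a$, respectively $b$, logarithms of chordal distances to points. Hence $\int_Z|\operatorname{grad}\varphi|$ is bounded in terms of $a$ and $b$ alone, uniformly in $x\in\Omega$. Dominated convergence therefore applies to (8).

The average of $K_{34}$ over a fibre of $P$ is zero. Indeed, it is unchanged by cyclic permutations of $e_2,e_3,e_4$, and the cyclic sum vanishes by the Bianchi identity. Thus (7) becomes
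$$\int_\Omega I(x)\,dx\le0,\qquad I(x)=\operatorname{av}_Z\Big(m\kappa+\tfrac12\langle\operatorname{grad}\kappa,\operatorname{grad}\varphi\rangle\Big). \tag{9}$$

**Step 3: the fibre integral.** Off $D_x$ we have $(Y_{1c}+iY_{2c})\log u=0$. Apply $Y_{1c}-iY_{2c}$ and use $[Y_{1c},Y_{2c}]=Y_{12}$. This gives
$$(Y_{1c}^2+Y_{2c}^2)\log u=-m.$$
Summing over $c=3,4$, we get $\Delta\varphi=-2m$ off $D_x$.

By the Poincaré–Lelong formula, the singular part of the distribution $\Delta\varphi$ is a constant multiple of the area measure of $D_x$. The constant is determined by the fact that $\Delta\varphi$ has total mass zero. Hence
$$\operatorname{av}_Z\langle\operatorname{grad}\kappa,\operatorname{grad}\varphi\rangle=2m\,(\operatorname{av}_Z\kappa-\operatorname{av}_{D_x}\kappa),$$
and so
$$I(x)=m\,\big(2\operatorname{av}_Z\kappa-\operatorname{av}_{D_x}\kappa\big).$$

By Corollary 4 and (3), $I>0$ on the open set $\Omega$. Now (9) forces $\Omega=\emptyset$. ∎

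*Remark.* On a complex hyperbolic surface with $1\le\kappa\le4$, the Kähler form is a parallel section of $V_{2,0}$. Its curve $D$ consists of the complex lines, with both orientations. There $\operatorname{av}_D\kappa=4$ and $\operatorname{av}_Z\kappa=2$, so $I=0$. Thus (3) is sharp for $\beta=1$.

We need a version for sections defined only up to scale. Call a family of smooth local sections $F_\alpha$ of $V_{a,b}$, on an open cover of $M$, an **invariant divisor** if:

* the $F_\alpha$ are not all zero;
* on overlaps they differ by nowhere-vanishing smooth functions;
* each $F_\alpha$ satisfies (4) for some smooth local one-form $\lambda_\alpha$.

**Corollary 6.** *There is no invariant divisor of bidegree $(a,a)$ with $a>0$.*

*Proof.* Put $F^*(\pi,\rho)=\overline{F(j\pi,j\rho)}$. This operation is antilinear and parallel, so $F_\alpha^*$ satisfies (4) with $\bar\lambda_\alpha$.

The products $F_\alpha F_\alpha^*$ differ by positive functions on overlaps. Using a partition of unity, we can rescale them by positive functions so that they glue to a nonzero global section of $V_{2a,2a}$. Rescaling preserves the form of (4), and a partition of unity combines the local one-forms into a global $\lambda$. This contradicts Proposition 5. ∎

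## 6. Proofs of Theorems B(1) and A

Let $f$ be as in Lemma 1. For a nonzero null vector $\xi=\pi\otimes\rho$, the condition $f(\xi)\perp\xi$ lets us write
$$f(\xi)=\eta_+\otimes\rho+\pi\otimes\eta_- .$$
Put
$$F_+=\varepsilon(\eta_+,\pi),\qquad F_-=\varepsilon(\eta_-,\rho).$$

The contraction of $f(\xi)$ with $\pi$ is a polynomial, and it equals $F_+\rho$. Since the two coordinates of $\rho$ are coprime, $F_+$ is itself a polynomial. The same applies to $F_-$. Thus $F_+$ and $F_-$ are global sections of $V_{k+1,k-1}$ and $V_{k-1,k+1}$. They are the two halves of the $\mathcal H_{k,1}$-component of $f$. From (1) we get
$$\mathcal XF_\pm=0,\qquad -2F_+F_-=\langle f(\xi),f(\xi)\rangle=0 . \tag{10}$$

The sections $F_+$ and $F_-$ cannot both vanish identically. Otherwise $f(\xi)=h\,\xi$ for a nonzero section $h$ of $V_{k-1,k-1}$ with $\mathcal Xh=0$, contradicting Proposition 5. Reversing the orientation if necessary, we assume that $F_+\not\equiv0$.

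### Proof of Theorem B(1)

For $F_+$ we have $\beta=1/k$, so
$$\frac\beta{2+2\beta}=\frac1{2k+2}\le\frac18 .$$
Proposition 5 gives $F_+=0$, a contradiction. ∎

### Proof of Theorem A

Now the metric and $f$ are analytic. We will split $F_+$ into two invariant factors and recombine them into an invariant divisor of bidegree $(a,a)$.

**Step 1: lowering the degree.** By analyticity, $F_+$ is nonzero on a dense subset of $M$. So (10) gives $F_-\equiv0$. Hence $f(\xi)\in S^+\otimes\rho$, and
$$\xi\wedge f(\xi)\in\Lambda^2S^+\otimes\operatorname{Sym}^2S^-=\Lambda^-_{\mathbb C}.$$
The self-dual part of $v\wedge f(v)$ therefore vanishes on the null cone, and so is divisible by $q$. Define
$$J(v)=\frac{2\,(v\wedge f(v))^+}{q(v)} .$$
This is an analytic field of real $\Lambda^+$-valued polynomials of degree $k-1$, and $(\nabla_vJ)(v)=0$.

Regard bivectors as endomorphisms by $(y\wedge z)w=\langle y,w\rangle z-\langle z,w\rangle y$. For a real unit vector $v$, the endomorphism $J(v)$ is the self-dual orthogonal complex structure taking $v$ to $f(v)$. By homogeneity,
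$$J(v)v=f(v),\qquad J(v)^2=-q(v)^{k-1}.$$

Restrict $J$ to the null cone and view it as an $\mathfrak{sl}(S^+)$-valued polynomial of bidegree $(k-1,k-1)$. Since $k>1$,
$$J^2=0,\qquad\mathcal XJ=0,\qquad\varepsilon(J\pi,\pi)=F_+ . \tag{11}$$

**Step 2: the common factor of $J$ is invariant.** Near any point of $M$, choose analytic coordinates and an analytic orthonormal frame. The coefficients of $J$ and of the connection extend holomorphically to a ball $U\subset\mathbb C^4$. Then $J$ is a nonzero holomorphic section of $\mathcal O(k-1,k-1)^{\oplus3}$ on $U\times\mathbb P^1\times\mathbb P^1$.

Every holomorphic line bundle on this product is of the form $\mathcal O(a,b)$. So the codimension-one part of the zero locus of $J$, with multiplicities, is defined by a bihomogeneous polynomial $E$ with holomorphic coefficients. Write
$$J=E\,N,$$
where the zero set of $N$ has codimension at least two.

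The polynomial $E$ is unique up to a nowhere-vanishing function on $U$. Hence the local choices of $E$ differ by such functions on overlaps. Since $M$ is connected, they all have the same bidegree.

We now argue as in Darboux's theory of invariant curves. From $\mathcal XJ=0$ we get
$$\frac{\mathcal XE}{E}\,N=-\mathcal XN .$$
So $\mathcal XE/E$ is holomorphic outside the zero set of $N$, and hence everywhere by Hartogs' theorem. It has bidegree $(1,1)$, so it equals $\lambda(\xi)$ for a holomorphic one-form $\lambda$.

Put $G=\varepsilon(N\pi,\pi)$. By (11) we have $EG=F_+$. Thus $G\not\equiv0$, and
$$\mathcal XE=\lambda(\xi)E,\qquad\mathcal XG=-\lambda(\xi)G . \tag{12}$$

**Step 3: the bidegrees.** Fix $x\in M$, and let $\mathcal O_x$ be the ring of germs of complex-valued analytic functions at $x$. The ring $\mathcal O_x[\pi,\rho]$ is a unique factorisation domain in which every unit is a square.

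The entries of $N$ have no common factor, and $N^2=0$. So
$$N=\begin{pmatrix}N_0&N_1\\N_2&-N_0\end{pmatrix},\qquad N_0^2=-N_1N_2,$$
with $N_1$ and $N_2$ coprime. Both are therefore squares, and
$$N=\varepsilon(\psi,\cdot)\,\psi$$
for a bihomogeneous $S^+$-valued polynomial $\psi$ with coprime components. Let $(p,r)$ be its bidegree. Then
$$\operatorname{bideg}E=(k-1-2p,\ k-1-2r),\qquad\operatorname{bideg}G=(2p+2,\ 2r). \tag{13}$$

We claim that $p+r$ is odd. Over real points near $x$, define
$$\psi^*(\pi,\rho)=j\,\psi(j\pi,j\rho).$$
This is again a polynomial of bidegree $(p,r)$ with coefficients in $\mathcal O_x$.

Since $J$ is real, $J(\bar\xi)=jJ(\xi)j^{-1}$. So wherever $J(\xi)\ne0$, both $\psi$ and $\psi^*$ span its image. Coprimality and equality of bidegrees then give $\psi^*=c\,\psi$ with $c\in\mathcal O_x$.

Applying $*$ again and using $j^2=-1$, we obtain
$$|c|^2\psi=\psi^{**}=(-1)^{1+p+r}\psi .$$
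Hence $p+r$ is odd. In particular, the integer $s=p-r$ is nonzero.

**Step 4: balancing.** By (13), the difference between the two degrees is $-2s$ for $E$ and $2(s+1)$ for $G$. Consider
$$E^{|s+1|}\,G^{|s|}.$$
The difference between its two degrees is $-2s|s+1|+2(s+1)|s|$. This is zero, because the integers $s$ and $s+1$ cannot have opposite signs. Its total degree is positive, because $s\ne0$ and $G$ has positive degree.

By Step 2 and (12), these local products form an invariant divisor of bidegree $(a,a)$ with $a>0$. This contradicts Corollary 6. So the field $f$ of Lemma 1 does not exist, and Theorem A is proved. ∎

The essential use of analyticity is in Step 2. For polynomials with merely smooth coefficients, the degree of the greatest common divisor can differ on different open sets.

## 7. A complement: transparent connections

The opposite extreme to ergodic parallel transport is a *transparent* connection, one whose holonomy along every closed geodesic is the identity.

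Nontrivial examples exist on negatively curved surfaces, as shown by Paternain [15]. In higher dimensions, triviality was known in the absence of twisted conformal Killing tensors [12] and for bundles of small rank [9]. To my knowledge the general case was open.

**Theorem C.** *Let $n\ge3$ and let the metric be smooth. A Hermitian vector bundle over $M$ with a transparent unitary connection has a global parallel unitary frame.*

*Proof.* Pull the bundle back to the unit tangent bundle $SM$. By the non-abelian Livšic theorem [8], transparency gives a smooth unitary frame on $SM$ that is parallel along the geodesic vector field $X$.

Let $A$ be the connection form in this frame, so that $A(X)=0$. Let $\Theta=dA+A\wedge A$ be the curvature. Since the connection is pulled back from $M$, the form $\Theta$ vanishes whenever one of its arguments is vertical.

Let $\alpha$ be the contact form on $SM$. The Chern–Simons form
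$$\mathrm{cs}=\operatorname{tr}\big(A\wedge\Theta-\tfrac13A\wedge A\wedge A\big)$$
satisfies $d\,\mathrm{cs}=\operatorname{tr}(\Theta\wedge\Theta)$. Since $n\ge3$, Stokes' theorem gives
$$\int_{SM}\mathrm{cs}\wedge(d\alpha)^{n-2}=\int_{SM}\operatorname{tr}(\Theta\wedge\Theta)\wedge\alpha\wedge(d\alpha)^{n-3}=0 .$$
The last integrand vanishes because it contains only $n-3$ vertical covectors, while a volume form needs $n-1$.

The top-degree form $\operatorname{tr}(A^3)\wedge(d\alpha)^{n-2}$ also vanishes, since its contraction with $X$ is zero. So $\int\operatorname{tr}(A\wedge\Theta)\wedge(d\alpha)^{n-2}=0$.

Identify the horizontal and vertical parts of $\ker\alpha$ with $v^\perp$. Let $\sigma$ and $\tau$ be the restrictions of $A$ to these two parts. Since $d\alpha$ pairs them by the metric, the last identity reads
$$\int_{SM}\langle\tau,\Theta(v,\cdot)\rangle=0, \tag{14}$$
where skew-Hermitian matrices carry the inner product $-\operatorname{tr}(BB')$.

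Because $A(X)=0$, we have $\Theta(X,\cdot)=\mathcal L_XA$. Evaluate this on the flow-invariant vector $(W,W')$ given by a normal Jacobi field $W$:
$$\Theta(v,W)=\frac d{dt}\big(\sigma(W)+\tau(W')\big).$$
Here $W''=-R_vW$, where $R_v=R(\cdot,v)v$. Since $W$ and $W'$ are arbitrary at any one time,
$$\sigma=-\tau',\qquad\Theta(v,\cdot)=-\tau''-\tau\circ R_v .$$

Substituting into (14) and integrating by parts along the flow gives
$$\int_{SM}\big(|\tau'|^2-\langle\tau\circ R_v,\tau\rangle\big)=0 .$$
The operator $R_v$ is negative definite on $v^\perp$. Hence $\tau=0$, then $\sigma=0$, and so $A=0$.

The frame is thus parallel on $SM$. It is constant along the fibres, and it descends to a parallel frame on $M$. ∎
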